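\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ka}{\kappa}
\newcommand{\na}{\nabla}
\newcommand{\ol}{\overline}

\begin{document}

\title[Curvature flow without boundary estimates]{Curvature flow of complete graphs in hyperbolic space without boundary estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, in corrected form, of L.~Xiao's theorem on the modified general curvature flow in hyperbolic space. One interior curvature estimate replaces the approximating Dirichlet problems and their boundary estimates, and it works for every $\sigma\in(0,1)$. A correction is needed because, as we show by an example, the flow can leave the admissible cone. This is the only obstruction to long time existence, and it disappears when the speed is renormalized.
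\end{abstract}

\maketitle

\section{Introduction}\label{Int}

This paper concerns the evolution
\begin{equation}\label{flow}
\dot{\mathbf X}=(f(\ka)-\sigma)N
\end{equation}
of a complete hypersurface of $\HH^{n+1}$, $n\ge2$, whose boundary at infinity is held fixed. Here $N$ is the unit normal, $\ka=(\ka_1,\dots,\ka_n)$ is the vector of principal curvatures, and $\sigma\in(0,1)$. Xiao \cite{X} calls \eqref{flow} the modified general curvature flow.

We realize $\HH^{n+1}$ as the half-space $\{x_{n+1}>0\}$ with metric $\bar g=x_{n+1}^{-2}\sum dx_i^2$. Let $K\subset\R^n$ be an open symmetric convex cone containing the positive cone $K_n^+$, and put $\one=(1,\dots,1)$. The symmetric function $f\in C^\infty(K)\cap C(\ol K)$ is required to satisfy
\begin{gather}
f_i:=\partial f/\partial\ka_i>0\ \text{ and $f$ is concave in $K$},\label{f1}\\
f>0\text{ in }K,\quad f=0\text{ on }\partial K,\quad f(\one)=1,\quad f(s\ka)=sf(\ka)\ \ (s>0).\label{f2}
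\end{gather}

Let $\Omega\subset\R^n$ be a bounded smooth domain and $d=\operatorname{dist}(\cdot,\partial\Omega)$. For the graph of a positive function $u$ on $\Omega$, oriented upward, we write $\ka[u]$ for the curvatures and $w=\sqrt{1+|Du|^2}$. We call $u$ \emph{admissible} if $\ka[u]\in K$. For graphs, \eqref{flow} becomes
\begin{equation}\label{P}
\left\{\begin{aligned}
u_t&=uw\,(f(\ka[u])-\sigma)&&\text{in }\Omega\times(0,T),\\
u&=0&&\text{on }\partial\Omega\times[0,T),\\
u&=u_0&&\text{on }\Omega\times\{0\}.
\end{aligned}\right.
\end{equation}
Solutions are understood to be positive, classical, and continuous up to the parabolic boundary. As in \cite{X}, where the second inequality is strict, we assume
\begin{equation}\label{init}
f(\ka[u_0])\le\sigma\le 1/w(u_0).
\end{equation}
We also take $u_0$ to be \emph{tame}, meaning that $|D^ku_0|\le C_kd^{1-k}$ for all $k\ge0$. This covers both kinds of data in \cite{X}: functions in $C^\infty(\ol\Omega)$ that vanish on $\partial\Omega$, and constant mean curvature graphs.

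Theorem 1.1 of \cite{X} assumes that $\partial\Omega$ is mean convex, that $\sigma>\sigma_0\approx0.146$, and that $f$ obeys a further growth condition. It asserts that \eqref{P} has a unique admissible solution for all time, with bounded curvature, which converges to a stationary solution. \emph{As stated, this is false}: the solution need not remain admissible (Theorem \ref{ex}). In \cite[\S7]{X} uniform ellipticity is deduced from the curvature bound alone, but that step also needs a positive lower bound for $f$.

We prove all the assertions of that theorem whenever $f$ stays away from zero on bounded time intervals. We also prove them with no proviso for the renormalized speed $\hat f$, defined on all of $\R^n$ by
\begin{equation}\label{hat}
f\big(\ka+(\sigma-\hat f(\ka))\one\big)=\sigma .
\end{equation}
Since $\{\hat f=\sigma\}=\{f=\sigma\}$, the two flows have the same stationary solutions. Neither the restriction on $\sigma$ nor the growth condition is needed.

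\begin{theorem}\label{main}
Let $\partial\Omega$ have nonnegative mean curvature, let $\sigma\in(0,1)$, and let $f$ satisfy \eqref{f1}--\eqref{f2}.

\textup{(i)} There is exactly one admissible $\tilde u\in C^2(\Omega)\cap C(\ol\Omega)$ with $f(\ka[\tilde u])=\sigma$ in $\Omega$ and $\tilde u=0$ on $\partial\Omega$. It lies in $C^\infty(\Omega)\cap C^1(\ol\Omega)$, and its graph is complete and has bounded principal curvatures.

\textup{(ii)} Let $u_0$ be tame and admissible and satisfy \eqref{init}. Then \eqref{P} has an admissible solution $u\in C^\infty(\Omega\times[0,T))$, $0<T\le\infty$, with the following properties. For each $T'<T$ it is the only admissible solution on $[0,T']$, and it lies in $W^{2,1}_p(\Omega\times(0,T'))$ for all $p<\infty$. For all $t<T$,
\begin{equation}\label{est}
w\le1/\sigma,\qquad |\ka[u]|+u|D^2u|\le C,\qquad \|u^2(\cdot,t)\|_{C^{1,1}(\ol\Omega)}\le C,
\end{equation}
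where $C$ depends only on $n$, $\sigma$, $\Omega$ and $\sup|\ka[u_0]|$. Finally, either
\begin{itemize}
\item[(a)] $T=\infty$ and $u(\cdot,t)\to\tilde u$ uniformly as $t\to\infty$, or
\item[(b)] $T<\infty$ and $\inf_{\Omega\times[0,T)}f(\ka[u])=0$.
\end{itemize}
If $K=K_n^+$, then \textup{(a)} holds.

\textup{(iii)} If $(f,K)$ is replaced by $(\hat f,\R^n)$, then \textup{(ii)} remains true and \textup{(a)} always holds, with the same limit $\tilde u$. Every $u_0$ allowed in \textup{(ii)} is allowed here.
\end{theorem}

Alternative (b) cannot be removed. Write $H=\frac1n\sum\ka_i$.

\begin{theorem}\label{ex}
Let $\Omega$ be the unit ball, $f=H$, $K=\{H>0\}$ and $\sigma=3/5$. There is $u_0\in C^\infty(\ol\Omega)$, vanishing on $\partial\Omega$ and satisfying $0<H<\sigma<1/w$ in $\Omega$, for which \eqref{P} has no admissible solution on $\Omega\times[0,\infty)$.
\end{theorem}

\begin{remark}
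The $W^{2,1}_p$ statement of \cite{X} has to be read on bounded time intervals, because $\tilde u\not\equiv0$. As in \cite{GS,X}, all hypersurfaces are graphs over $\Omega$, and uniqueness refers to this class.
\end{remark}

Part (i) was proved by Guan and Spruck \cite{GS} for $\sigma>0.3704$, under the growth condition. The full range of $\sigma$ was reached for $K=K_n^+$ in \cite{GSX}, and for particular functions $f$ in \cite{Lu,MY,ShS,W}, among others. For general $f$ it is posed as a question in \cite{MY}, and we know of no earlier answer.

The proof in \cite{X} lifts the boundary to height $\epsilon$, estimates second derivatives there, and then applies a global maximum principle to $\ka_{\max}/(w^{-1}-a)$, a quotient taken from \cite{GSS,GS}. We work on the complete graph, so there is no boundary to estimate. We multiply the same quotient by $\zeta^8$, where $\zeta$ is the hyperbolic sine of the distance to a totally geodesic hemisphere. This factor localizes the estimate, and its convexity absorbs the term that gave rise to $\sigma_0$. Small hemispheres reach all points near infinity, and the choice $\zeta=1/x_{n+1}$ handles the compact remainder.

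The localized estimate, including its splitting of indices, is modelled on the Euclidean one of Sheng, Urbas and Wang \cite{SUW}. Sui and Sun \cite{SS} used Pogorelov type estimates in $\HH^{n+1}$ for the $k$-th mean curvature, and powers of the height serve as weights in \cite{GSS,GSX}. The spherical barriers, the bound $w\le1/\sigma$ and the monotonicity behind Lemma \ref{comp} come from \cite{GS}, and the preservation of \eqref{init} from \cite{X}. We prove all of these facts here. The function $\hat f$ is, up to normalization, the canonical operator of Harvey and Lawson \cite{HL}. Besides standard formulas, Schauder theory and the Evans--Krylov theorem, we quote only the existence of constant mean curvature graphs, which supplies an initial surface for (i).

Section \ref{For} collects facts about graphs, and Section \ref{Se} contains short time existence and the evolution equations. Sections \ref{Gre} and \ref{C2} give the gradient and curvature estimates. Theorem \ref{main} is proved in Section \ref{Con} and Theorem \ref{ex} in Section \ref{Ex}.

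\section{Formulas for hyperbolic principal curvatures}\label{For}

\subsection{The two speeds}
Concavity, symmetry and homogeneity give $0<f\le H$, $\sum f_i\ka_i=f$ and $\sum f_i\ge1$ in $K$. So along each line parallel to $\one$, the function $f$ increases from $0$ to $\infty$ with slope at least $1$. Hence \eqref{hat} defines a smooth symmetric function $\hat f$, and
\begin{equation}\label{order}
f\le\hat f\le\sigma\quad\text{on }\{\ka\in K:f(\ka)\le\sigma\}.
\end{equation}
It is concave, because its hypograph is an affine preimage of the convex set $\{f\ge\sigma\}$. With $\mu=\ka+(\sigma-\hat f(\ka))\one$ we find
\[
\hat f_i=\frac{f_i(\mu)}{\sum_j f_j(\mu)},\qquad \sum\hat f_i\ka_i=\hat f-\sigma+\frac{\sigma}{\sum_j f_j(\mu)}.
\]

\emph{From here to the end of Section \ref{C2}, the pair $(f,K)$ stands for either the given pair or $(\hat f,\R^n)$.} We order $\ka_1\ge\dots\ge\ka_n$ and set
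\[
F=f(\ka),\quad \psi=F-\sigma,\quad \cT=\sum f_i,\quad \cS=\sum f_i\ka_i^2,\quad m=\sum f_i\ka_i-\psi .
\]
In both cases \eqref{f1} holds, $f(s\one)=s$ whenever $s\one\in K$, and
\begin{equation}\label{basic}
\cT\ge1,\qquad 0\le m\le\sigma,\qquad \ka_n\le F\le H,\qquad f_1\le\dots\le f_n .
\end{equation}
For the given speed, $m=\sigma$. We also regard $F$ as a concave increasing function of a symmetric matrix, with derivatives $F^{ij}$ and $F^{ij,kl}$.

\subsection{Vertical graphs}
Put $\eta=1/w$ and $\gamma=(I+Du\otimes Du)^{-1/2}$. The numbers $\ka_i[u]$ are the eigenvalues of
\begin{equation}\label{A}
A[u]=\eta\,(I+u\,\gamma D^2u\,\gamma);
\end{equation}
see \cite[\S2]{GS}. The flow is invariant under the rescalings
\begin{equation}\label{chart}
u\longmapsto d(x_0)^{-1}\,u(x_0+d(x_0)\xi,\,t),\qquad |\xi|<1/2,\quad x_0\in\Omega .
\end{equation}
We refer to the coordinates $\xi$ as \emph{charts}. Let $\tau=\sqrt{1-\sigma^2}/\sigma$, and let $r_0$ be the radius of a uniform interior ball for $\Omega$.

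\begin{lemma}\label{height}
Let $u\in C^2(\Omega)\cap C(\ol\Omega)$ be admissible, vanish on $\partial\Omega$, and satisfy $F\le\sigma\le\eta$. Then, with $c=c(\sigma)>0$ and $C=C(\sigma,\Omega)$,
\begin{equation}\label{hgt}
cd\le u\le\tau d,\qquad u\ge\tau d-Cd^2 .
\end{equation}
If $u$ is also tame, then $u\in C^1(\ol\Omega)\cap W^{2,p}(\Omega)$ for all $p<\infty$, and $\ka[u]\to\sigma\one$ as $d\to0$. The norms and the rate are controlled by the constants $C_k$.
\end{lemma}

\begin{proof}
The upper bound holds because $|Du|\le\tau$. For $s\in(\sigma,1)$, the cap
\[
\sqrt{R^2-|x-x_0|^2}-sR,\qquad R=r/\sqrt{1-s^2},
\]
over $B_r(x_0)$ has $\ka=s\one$. It lies below $u$ for small $r$. As $r$ increases with $\ol B_r(x_0)\subset\Omega$ it cannot touch $u$, since a first contact would give $F\ge s>\sigma$. Letting $s\downarrow\sigma$, we see that $u$ lies above the cap of curvature $\sigma$ over any ball in $\Omega$. This cap has slope $\tau$ at its edge. The balls $B_{d(x)}(x)$ and the interior tangent balls of radius $r_0$ give the two lower bounds.

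If $u$ is tame, then in a chart near $\partial\Omega$ the rescaling of $u-\tau d$ is $O(d(x_0))$ and is bounded in every $C^k$. By interpolation, for each $\epsilon>0$,
\[
|D(u-\tau d)|\le C_\epsilon d^{1-\epsilon},\qquad |D^2u|\le C_\epsilon d^{-\epsilon}
\]
near $\partial\Omega$. With \eqref{A}, this gives the remaining claims.
\end{proof}

\begin{lemma}\label{comp}
Let $u$ solve \eqref{P} on $[0,T']$ with $F\le\sigma\le\eta$. If $v$ is an admissible subsolution and $v\le u$ on the parabolic boundary, then $v\le u$. The same holds for supersolutions with the inequalities reversed.
\end{lemma}

\begin{proof}
At a given point, consider the concave function
\begin{equation}\label{Phi}
\Phi(s)=F\big(\eta(I+s\,\gamma D^2u\,\gamma)\big),\qquad \Phi(0)=\eta\ge\sigma\ge\Phi(u).
\end{equation}
It is defined on an interval containing $[0,u]$. By concavity, $\Phi(s)\le\Phi(u)$ for $s\ge u$ and $\Phi(s)\ge\Phi(u)$ for $0\le s\le u$. At a positive maximum of $v-u-\epsilon t$ we would have $v>u$, $Dv=Du$ and $D^2v\le D^2u$, and therefore
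\[
u_t+\epsilon\le v_t\le vw(\Phi(v)-\sigma)\le uw(\Phi(u)-\sigma)=u_t .
\]
This is impossible. At a negative minimum of $v-u+\epsilon t$, for a supersolution $v$, the same chain holds with the inequalities reversed and $-\epsilon$ in place of $\epsilon$.
\end{proof}

\section{Short time existence and evolution equations}\label{Se}

\subsection{Short time existence}
A solution is \emph{tame on $[0,T']$} if $u\ge cd$ for some $c>0$, $|D^k\partial_t^ju|\le C_{jk}d^{1-k}$ for all $j,k\ge0$, and $\ka[u]$ stays in a compact subset of $K$. A linear operator is \emph{uniform} if in the charts it is uniformly parabolic with bounded coefficients, independently of $x_0$.

Uniform operators obey the maximum principle for bounded functions: if $Lv\le0$ and $v(\cdot,0)\le0$, then $v\le0$. Indeed, let $u_0$ be tame with $u_0\ge cd$. For large $\Lambda$, the function $e^{\Lambda t}/u_0$ is a strict supersolution that tends to $\infty$ at $\partial\Omega$, and we compare $v$ with its small multiples.

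\begin{proposition}\label{short}
Let $u_0$ be tame and admissible and satisfy \eqref{init}. Then \eqref{P} has a tame solution on some interval $[0,t_0]$. The time $t_0$ and the bounds depend on $u_0$ only through the $C_k$ and a compact subset of $K$ containing $\ka[u_0]$.
\end{proposition}

\begin{proof}
By Lemma \ref{height}, $u_0\ge cd$ and such a compact set exists. We use the usual contraction argument (cf.\ \cite[Chapter 8]{Lun}). Put $u=u_0e^v$. The problem becomes $v_t=G[v]:=w(F-\sigma)$ with $v(\cdot,0)=0$. In each chart, $G$ is a smooth function of $(\xi,v,Dv,D^2v)$ near $v=0$, with bounds independent of $x_0$. Write $G[v]=G[0]+G'[0]v+R[v]$. The operator $L=\partial_t-G'[0]$ is uniform.

Let $\|\cdot\|_\alpha$ and $\|\cdot\|_{2+\alpha}$ be the suprema over all charts of the parabolic H\"older norms on $[0,t_0]$, where $t_0\le1$. Solve $Lv=g$ with zero data on smooth domains exhausting $\Omega$. The maximum principle and the local Schauder estimates produce a unique bounded solution on $\Omega$, with $\|v\|_{2+\alpha}\le C\|g\|_\alpha$.

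If $v(\cdot,0)=0$, then $v,Dv,D^2v$ are $O(t_0^{\alpha/2}\|v\|_{2+\alpha})$ in the charts. Since $R$ vanishes to second order at $0$, any two such functions of norm at most $M$ satisfy, for small $t_0$,
\[
\|R[v]-R[v']\|_\alpha\le C(M)\,t_0^{\alpha/2}\,\|v-v'\|_{2+\alpha}.
\]
So for $M$ large and then $t_0$ small, $v\mapsto L^{-1}(G[0]+R[v])$ is a contraction of this ball. Schauder estimates for the differentiated equation bound all higher derivatives of the fixed point, up to $t=0$.
\end{proof}

\subsection{Evolution equations}
Let $\na$ be the connection of the induced metric and $h$ the second fundamental form. Put $\cL=\partial_t-F^{ij}\na_{ij}$, with $\partial_t$ taken along the normal trajectories \eqref{flow}. For a tame solution, $\cL$ is uniform.

We let $\zeta$ denote one of the ambient functions
\begin{equation}\label{zeta}
\rho=\frac1{x_{n+1}},\qquad \zeta_B=\frac{r^2-|x-x_0|^2-x_{n+1}^2}{2r\,x_{n+1}}\quad\text{for }B=B_r(x_0)\subset\R^n .
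\end{equation}
The second is the hyperbolic sine of the signed distance to the hemisphere over $B$. Both are linear functions in the hyperboloid model, and
\[
\bar\na^2\zeta=\zeta\bar g,\qquad |\bar\na\rho|=\rho,\qquad |\bar\na\zeta_B|^2=1+\zeta_B^2 .
\]
Put $y_i=\na_i\log\rho$, so that $|y|\le1$.

\begin{lemma}\label{evol}
In an orthonormal frame that diagonalizes $h$ at a given point, $\eta_i=(\ka_i-\eta)y_i$ and
\begin{align}
\cL\psi&=(\cS-\cT)\psi,\label{Lpsi}\\
\cL h^1_1&=\ka_1(\cS+\cT)-m\ka_1^2-m-2\psi+Q,\qquad Q=F^{ij,kl}h_{ij;1}h_{kl;1},\label{Lh}\\
\cL\zeta&=-\cT\zeta-m\,N\zeta,\label{Lzeta}\\
\cL\eta&=\eta(\cS+\cT)-m\eta^2-m-2\psi+2\sum f_iy_i\eta_i .\label{Leta}
\end{align}
\end{lemma}

\begin{proof}
A normal variation with speed $\psi$ satisfies (see \cite[Chapter 2]{Ge})
\[
\dot N=-\na\psi,\qquad \dot h^i_j=\na^i\na_j\psi+\psi(h^i_kh^k_j-\delta^i_j).
\]
Contracting with $F^{ij}$ gives \eqref{Lpsi}. To get \eqref{Lh}, insert $\na_{11}F=\sum f_ih_{ii;11}+Q$ and the commutation formula $h_{ii;11}=h_{11;ii}+(\ka_1\ka_i-1)(\ka_i-\ka_1)$, and use $\sum f_i\ka_i=m+\psi$.

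Next, $\dot\zeta=\psi N\zeta$ and $\na_{ij}\zeta=\zeta\delta_{ij}+h_{ij}N\zeta$, which gives \eqref{Lzeta}. Also
\[
\na_i(N\zeta)=-h_{ij}\zeta_j,\qquad \partial_t(N\zeta)=\psi\zeta-\langle\na\psi,\na\zeta\rangle .
\]
By the Codazzi equation, $\cL(N\zeta)=\cS\,N\zeta+(m+2\psi)\zeta$. Now take $\zeta=\rho$, for which $N\rho=-\eta\rho$. The quotient rule yields the formula for $\eta_i$ and \eqref{Leta}.
\end{proof}

\section{Gradient estimates}\label{Gre}

In this section and the next, $u$ is a tame solution on $[0,T']$ whose initial value satisfies \eqref{init}.

\begin{proposition}\label{grad}
We have $F\le\sigma\le\eta$ on $\Omega\times[0,T']$.
\end{proposition}

\begin{proof}
By \eqref{Lpsi} and the maximum principle, $\psi\le0$. Concavity gives $\sum f_i(\eta-\ka_i)\ge f(\eta\one)-F=\eta-F$. Rearranging \eqref{Leta}, we obtain
\begin{equation}\label{etaineq}
\begin{aligned}
\cL\eta-2\sum f_iy_i\eta_i&=\eta\sum f_i(\ka_i-\eta)^2+(1-\eta^2)\Big(\sum f_i(\eta-\ka_i)-\psi\Big)\\
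&\ge(1-\eta^2)(\eta-\sigma).
\end{aligned}
\end{equation}
Now apply the maximum principle to $\sigma-\eta$.
\end{proof}

Thus Lemma \ref{height} applies at each time. In particular $F\to\sigma$ at $\partial\Omega$, uniformly on $[0,T']$.

\section{$C^2$ global estimates}\label{C2}

Here $C$ depends only on $n$, $\sigma$, $\Omega$ and $\sup|\ka[u_0]|$. Put $a=\sigma/2$ and $q_i=\na_i\log(\eta-a)$. Then $a\le\eta-a\le1$ and $|q_i|\le(|\ka_i|+1)/a$. We use the identity $\cL\log v=\cL v/v+\sum f_iv_i^2/v^2$. Since $\eta/(\eta-a)\ge1+a$ and $m\eta^2+m+2\psi\le4a$, equation \eqref{Leta} gives
\begin{equation}\label{logeta}
-\cL\log(\eta-a)\le-(1+a)\cS-\cT+4-\sum f_i(q_i^2+2q_iy_i).
\end{equation}

The first lemma is needed only for $\hat f$, since the given speed is positive. Its proof follows a device of Tso \cite{Ts}.

\begin{lemma}\label{speed}
We have $F\ge-C$.
\end{lemma}

\begin{proof}
The function $-\psi/(\eta-a)$ tends to $0$ at $\partial\Omega$. Suppose it has a positive maximum with $t>0$. There $\psi_i/\psi=q_i$, so \eqref{Lpsi} and \eqref{logeta} give
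\[
0\le-a\cS+4+2\sum f_i|q_i|\le-\tfrac a2\cS+C\cT .
\]
As $f_n\ge\cT/n$, we get $\ka_n^2\le n\cS/\cT\le C$. Hence $F\ge\ka_n\ge-C$ at that point, which bounds the maximum.
\end{proof}

\begin{lemma}\label{key}
Let $\zeta$ be as in \eqref{zeta}. Suppose that
\[
W=\frac{\zeta^8\ka_1}{\eta-a}
\]
has a positive local maximum in $\Omega\times(0,T']$ at a point where $\zeta>0$. Then $\ka_1\le CZ$ at that point, where $Z=|\bar\na\zeta|/\zeta\ge1$.
\end{lemma}

\begin{proof}
By Lemma \ref{speed} we may assume $\ka_1\ge\max\{8Z,\,2|\psi|,\,n|F|\}$. Since $H\ge F$, this implies $|\ka_i|\le n\ka_1$ for all $i$.

Extend the principal direction $e_1$ by parallel transport along geodesics from the point, and keep it constant in time. Then $h(e_1,e_1)/|e_1|^2\le\ka_1$, with equality at the point, and there this function satisfies \eqref{Lh}. We use it in place of $\ka_1$. With $b_i=h_{11;i}/\ka_1$ and $z_i=\zeta_i/\zeta$, the condition $\na W=0$ reads
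\begin{equation}\label{crit}
b_i=q_i-8z_i .
\end{equation}
From \eqref{Lh} and \eqref{Lzeta},
\begin{align*}
\cL\log h^1_1&\le\cS+\cT-m\ka_1+1+Q/\ka_1+\sum f_ib_i^2,\\
8\,\cL\log\zeta&\le-8\cT+8mZ+8\sum f_iz_i^2 .
\end{align*}
Add these to \eqref{logeta} and use $\ka_1\ge8Z$ and $\cT\ge1$. Since $\cL\log W\ge0$,
\begin{equation}\label{sum}
0\le-a\cS-3\cT+\frac Q{\ka_1}+\sum f_iB_i,\qquad B_i=b_i^2-q_i^2-2q_iy_i+8z_i^2 .
\end{equation}

Let $J=\{i:\ka_i\ge-\ka_1/5\text{ and }f_i\ge4f_1\}$. Recall the formula \cite[\S2.1]{Ge}
\[
Q=\sum_{i,j}f_{ij}h_{ii;1}h_{jj;1}+\sum_{i\ne j}\frac{f_i-f_j}{\ka_i-\ka_j}h_{ij;1}^2 .
\]
By concavity, the first sum and each term of the second are nonpositive. Since $h_{1i;1}=h_{11;i}$,
\[
\frac Q{\ka_1}\le-2\sum_{i\in J}\frac{\ka_1(f_i-f_1)}{\ka_1-\ka_i}\,b_i^2\le-\frac54\sum_{i\in J}f_ib_i^2 .
\]
For $i\in J$ we use \eqref{crit} in the form $8z_i^2\le\frac14(b_i^2+q_i^2)$, and get
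\[
B_i-\tfrac54b_i^2\le-\tfrac34q_i^2+2|q_i|\le2 .
\]
For $i\notin J$, either $\ka_i^2>\ka_1^2/25$ or $f_i<4f_1$, and in both cases $f_i\le25\cS/\ka_1^2$. Moreover, by \eqref{crit},
\[
B_i=72z_i^2-16q_iz_i-2q_iy_i\le CZ\ka_1 .
\]
Hence \eqref{sum} gives $0\le(CZ/\ka_1-a)\cS-\cT$. This forces $\ka_1\le CZ/a$.
\end{proof}

\begin{theorem}\label{curv}
We have $|\ka|\le C$ on $\Omega\times[0,T']$.
\end{theorem}

\begin{proof}
Since $H\ge F\ge-C$, it is enough to bound $\ka_1$ from above. Let $\delta_0=\sigma^2r_0/2$.

First let $x$ be a point with $\delta:=d(x)\le\delta_0$. Let $B$ be the ball of radius $r=\delta/\sigma^2=(1+\tau^2)\delta$ whose centre lies on the inner normal through $x$, at distance $r+\delta/2\le r_0$ from its foot on $\partial\Omega$. Then $d\ge\delta/2$ on $B$. By \eqref{hgt}, on the graph over $B$ and at all times,
\[
\zeta_B\le\frac r{2u}\le C,\qquad
\zeta_B(x,u(x,t))\ge\frac{r\delta-\delta^2/4-\tau^2\delta^2}{2r\tau\delta}=\frac{3\sigma^2}{8\tau}.
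\]
The closure of $\{\zeta_B>0\}$ lies in the compact set $\ol B\times[0,T']$. So if $W$ is positive somewhere in $\{\zeta_B>0\}$, it attains its maximum over that set. If this happens at $t=0$, then $W\le C$. Otherwise Lemma \ref{key} gives $W\le C\zeta_B^7(1+\zeta_B^2)^{1/2}\le C$. Evaluating $W$ at $x$, we obtain $\ka_1(x,t)\le C$.

On the remaining set $\{d\ge\delta_0\}\times[0,T']$ take $\zeta=\rho$. It is bounded above and below by \eqref{hgt}, and $Z=1$. We have just shown that $W\le C$ on the parabolic boundary of this set, and Lemma \ref{key} bounds $W$ at any other maximum.
\end{proof}

\section{Convergence to a stationary solution}\label{Con}

We now prove Theorem \ref{main}. We use the Evans--Krylov and Schauder estimates in the following form; see \cite{Kr} and \cite[Chapter XIV]{Li}. Let $G$ be smooth, elliptic and concave in its matrix argument, on an open set that is convex in that argument. Suppose a smooth solution of $v_t=G(D^2v,Dv,v)$ in a parabolic cylinder keeps $(D^2v,Dv,v)$ in a fixed compact subset of that set. Then all derivatives of $v$ are bounded on smaller cylinders with the same top, by constants that do not depend on $v$.

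\subsection{Long time existence}
For either speed, let $[0,T)$ be the maximal interval on which there is a solution that is tame on every $[0,T']$, $T'<T$. Proposition \ref{short} gives $T>0$. Proposition \ref{grad} and Lemma \ref{comp} give uniqueness among all admissible solutions. The bounds \eqref{est} follow from Proposition \ref{grad}, Theorem \ref{curv}, \eqref{A} and
\[
D^2(u^2)=2\,Du\otimes Du+2\,uD^2u .
\]
Since $u_t$ is bounded, Lemma \ref{height} gives the $W^{2,1}_p$ regularity.

Suppose $\ka[u]$ stays in a compact subset of $K$ on $[0,T)$. By Theorem \ref{curv}, this is automatic for $\hat f$, and for $f$ it holds if $\inf F>0$. The quoted estimates then apply to the rescalings \eqref{chart}. They show that the constants $C_{jk}$ can be chosen independently of $t<T$. If $T$ were finite, Proposition \ref{short} would continue the solution beyond $T$. Thus $T=\infty$ for $\hat f$, while for $f$ either $T=\infty$ or (b) holds.

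If $K=K_n^+$, then $\cS\le\ka_1F\le CF$. By \eqref{Lpsi}, $\cL F=(\sigma-F)(\cT-\cS)>0$ wherever $F<\min\{\sigma,1/C\}$. Since $F\to\sigma$ at $\partial\Omega$, it follows that $F\ge\min\{\inf F(\cdot,0),1/C\}>0$. So (b) does not occur.

\subsection{The limit of the renormalized flow}
Let $\hat u$ be a solution with speed $\hat f$ as above. It is nonincreasing in $t$, bounded below by $cd$, and tame with constants independent of $t$. Hence it converges, uniformly on $\ol\Omega$ and smoothly on compact subsets, to a tame function $\tilde u$. Since $\hat u_{tt}$ is bounded, $\hat u_t\to0$. So $\hat f(\ka[\tilde u])=\sigma$, that is, $\ka[\tilde u]\in K$ and $f(\ka[\tilde u])=\sigma$. The limit satisfies \eqref{est}, and $\tilde u\in C^1(\ol\Omega)$ by Lemma \ref{height}. Its graph is closed in $\HH^{n+1}$, hence complete.

For uniqueness, apply the strong maximum principle to \eqref{etaineq} on the graph of $\tilde u$. As $\eta=1$ at a maximum of $\tilde u$, we get $\eta>\sigma$ in $\Omega$. So the function \eqref{Phi}, formed with $\tilde u$, satisfies $\Phi(s)<\sigma$ for $s>\tilde u$ and $\Phi(s)>\sigma$ for $0<s<\tilde u$. Let $v$ be another admissible stationary solution. A positive maximum of $v-\tilde u$ would give $\sigma\le\Phi(v)<\sigma$, and a negative minimum would give $\sigma\ge\Phi(v)>\sigma$. Hence $v=\tilde u$. Together with \eqref{order}, this proves (iii).

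For (i) it remains to exhibit one initial surface, and only here do we use mean convexity. By Nelli and Spruck \cite{NS}, a bounded smooth mean convex domain carries a positive $u_0\in C^\infty(\Omega)\cap C(\ol\Omega)$ with
\[
H=\sigma\ \text{ and }\ w\le1/\sigma\ \text{ in }\Omega,\qquad u_0=0\ \text{ on }\partial\Omega .
\]
(This also follows from the quasilinear case $f=H$ of \cite[Theorem 1.3]{GS}.) Since $\hat f\le H$, condition \eqref{init} holds for $\hat f$. By \eqref{hgt}, the rescalings of $u_0$ are bounded above and below. They have bounded gradient and solve a uniformly elliptic quasilinear equation, so interior estimates show that $u_0$ is tame. This proves (i).

\subsection{The limit of the original flow}
Let $u$ be the solution with speed $f$, and suppose $T=\infty$. Let $\hat u$ be the solution with speed $\hat f$ and the same initial value. By \eqref{order}, $u$ is a subsolution of the renormalized flow. Also $\tilde u\le\hat u\le u_0$. Two applications of Lemma \ref{comp} give
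\[
\tilde u\le u\le\hat u .
\]
Hence $u\to\tilde u$ uniformly, and the proof of Theorem \ref{main} is complete.\qed

\section{Loss of admissibility}\label{Ex}

We prove Theorem \ref{ex}. Here $\hat f=H$, and \eqref{Lpsi} reads
\begin{equation}\label{LH}
\partial_tH=\tfrac1n\Delta H-(\sigma-H)\big(\tfrac1n|\ka|^2-1\big).
\end{equation}
We construct data for which $H$ is a small constant near a point where $|\ka|$ is large.

The paraboloid $u_*=\frac23(1-|x|^2)$ has $1\le w<\frac53$ in $\Omega$. Its principal curvatures are $\frac w2-\frac7{18w}$ and $\frac3{2w}-\frac{25}{18w^3}$, and both lie in $[\frac19,\frac35)$. We perturb it to $u_*+\epsilon^2\phi(x/\epsilon)$ with $\phi\in C_c^\infty(\R^n)$. In the variable $\xi=x/\epsilon$, the matrix \eqref{A} depends smoothly on $(\epsilon,\xi,\phi,D\phi,D^2\phi)$. At $\epsilon=0$ it equals $\frac19I+\frac23D^2\phi$, with mean curvature
\[
H_0=\tfrac19+\tfrac2{3n}\Delta\phi .
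\]

Take $\phi=\phi_1+3n\,\xi_1\xi_2\,\chi(|\xi|)$, chosen as follows.
\begin{itemize}
\item The function $\phi_1$ is radial and supported in $B_1$, with $|\Delta\phi_1|\le n/6$ and $\Delta\phi_1=-n/6$ near $0$. It exists because a radial function of mean zero in $C_c^\infty(B_1)$ has a potential supported in $B_1$.
\item The function $\chi$ is a logarithmic cutoff, equal to $1$ on $[0,2]$. We make $r|\chi'|+r^2|\chi''|$ so small that the second summand has Laplacian at most $n/12$ in absolute value.
\end{itemize}
Then $0\le H_0\le\frac29$ everywhere, $H_0=0$ near $0$, and $H_0\ge\frac1{18}$ outside $B_1$. The $(1,2)$ entry of $\frac19I+\frac23D^2\phi(0)$ is $2n$.

Apply the implicit function theorem to the Dirichlet problem in $B_2$, whose linearization at $\epsilon=0$ is a multiple of $\Delta$. For small $\epsilon,\delta>0$ it gives a function $\phi'$ on $\ol B_2$ whose perturbed paraboloid has mean curvature exactly $H_0+\delta$. Moreover $\phi'\to\phi$ smoothly as $\epsilon,\delta\to0$. Replace $\phi$ by $\phi+\vartheta(\phi'-\phi)$, where $\vartheta\in C_c^\infty(B_2)$ equals $1$ on $B_1$, and fix $\epsilon$ small. For all small $\delta>0$ we obtain functions $u_0^\delta$, bounded in each $C^k(\ol\Omega)$, with
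\[
0<H<\sigma<\eta\ \text{ in }\Omega,\qquad H\equiv\delta\ \text{ near }0,\qquad |\ka|^2\ge2n\ \text{ at }0 .
\]

Apply Proposition \ref{short} with $(\hat f,\R^n)$. The solutions $u^\delta$ exist on a common interval $[0,t_0]$, with bounds independent of $\delta$. By \eqref{LH}, $\partial_tH(0,0)\le\delta-\sigma\le-\frac12$, and so
\[
H(0,t)\le\delta-\tfrac12t+Ct^2 .
\]
Fix $t\in(0,t_0]$ with $Ct\le\frac14$, and then take $\delta<t/4$. Then $H(0,t)<0$. By Lemma \ref{comp}, any admissible solution with initial value $u_0^\delta$ coincides with $u^\delta$. Hence none exists up to time $t$.\qed

\begin{thebibliography}{99}

\bibitem{Ge} C. Gerhardt, \emph{Curvature Problems}, International Press, 2006.

\bibitem{GS} B. Guan and J. Spruck, \emph{Hypersurfaces of constant curvature in hyperbolic space II}, J. Eur. Math. Soc. 12 (2010), 797--817.

\bibitem{GSS} B. Guan, J. Spruck and M. Szapiel, \emph{Hypersurfaces of constant curvature in hyperbolic space I}, J. Geom. Anal. 19 (2009), 772--795.

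\bibitem{GSX} B. Guan, J. Spruck and L. Xiao, \emph{Interior curvature estimates and the asymptotic Plateau problem in hyperbolic space}, J. Differential Geom. 96 (2014), 201--222.

\bibitem{HL} F. R. Harvey and H. B. Lawson, Jr., \emph{The inhomogeneous Dirichlet problem for natural operators on manifolds}, arXiv:1805.11121.

\bibitem{Kr} N. V. Krylov, \emph{Nonlinear Elliptic and Parabolic Equations of the Second Order}, Reidel, 1987.

\bibitem{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{Lu} S. Lu, \emph{On the asymptotic Plateau problem in hyperbolic space}, arXiv:2206.00161.

\bibitem{Lun} A. Lunardi, \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, 1995.

\bibitem{MY} X. Mei and J. Yan, \emph{The asymptotic Plateau problem for hypersurfaces of constant $H_k$ curvature in hyperbolic space}, arXiv:2609.01104.

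\bibitem{NS} B. Nelli and J. Spruck, \emph{On the existence and uniqueness of constant mean curvature hypersurfaces in hyperbolic space}, in Geometric Analysis and the Calculus of Variations, International Press, 1996, 253--266.

\bibitem{SUW} W. Sheng, J. Urbas and X.-J. Wang, \emph{Interior curvature bounds for a class of curvature equations}, Duke Math. J. 123 (2004), 235--264.

\bibitem{ShS} S. Shi and Z. Sui, \emph{The asymptotic Plateau problem for $p$-convex hypersurfaces in hyperbolic space}, arXiv:2609.34751.

\bibitem{SS} Z. Sui and W. Sun, \emph{Smooth solutions to asymptotic Plateau type problem in hyperbolic space}, arXiv:2104.09751.

\bibitem{Ts} K. Tso, \emph{Deforming a hypersurface by its Gauss--Kronecker curvature}, Comm. Pure Appl. Math. 38 (1985), 867--882.

\bibitem{W} B. Wang, \emph{Hypersurfaces of constant higher order mean curvature in hyperbolic space with prescribed asymptotic boundary at infinity}, arXiv:2609.01565.

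\bibitem{X} L. Xiao, \emph{Curvature flow of complete hypersurfaces in hyperbolic space}, arXiv:1110.3000 (2011).

\end{thebibliography}

\end{document}
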